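# A uniformly pivotal test of the single-index hypothesis with root-n and minimax power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an omnibus test of the single-index hypothesis for a conditional mean or a conditional law. Its null limit is the Cramér–von Mises law, uniformly over links of Hölder smoothness above 1/2. The index may be unidentified, no density is required, and the dimension $p$ may be as large as $n^{1-c}$. For fixed $p$, the test detects every non-tangent local alternative to a regular null at rate $n^{-1/2}$. We show that no test has these properties below smoothness 1/2. We also determine the minimax rate for testing one unknown index against $k$ unknown indices.

## 1. Previous results and what is new

Let $X\in\mathbb R^p$, $p\ge2$, let $Y$ take values in a separable real Hilbert space $\mathcal H$, and put $m(x)=E[Y\mid X=x]$. We test
$$H_0:\quad m(X)=g(\beta\cdot X)\ \text{ for some unit vector }\beta\text{ and some link }g .$$
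The case $\mathcal H=\mathbb R$ is mean regression. The hypothesis $Y^*\perp X\mid\beta\cdot X$ for a real response $Y^*$ is the case $Y=\mathbf 1\{\Phi(Y^*)\le\cdot\}\in L^2[0,1]$, with $\Phi$ the normal distribution function. In that case $|Y|\le1$.

**Previous results.**

- Maistre and Patilea [1] treat both hypotheses for fixed $p$. They assume a root-$n$ index estimator, a Lipschitz index density, a link with Lipschitz second derivative, and more than eight moments. Their statistic is asymptotically standard normal and detects departures of size $r_n\gg n^{-1/2}h^{-1/4}$, where $h$ is a bandwidth. The conditions of the 2014 version force $h=o(n^{-2/5})$, so $r_n\gg n^{-2/5}$.
- The rate $n^{-1/2}$ itself is known for the mean [2, 3]. Stute and Zhu [3] assume a root-$n$ index estimator and two derivatives, both of the link and of the conditional means of their weights given the index. Their omnibus test is not pivotal.
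- Song [4] gives a distribution-free root-$n$ test of conditional independence of two scalars given an index. It also needs a root-$n$ estimator and two derivatives. The distribution-free tests of [5] need an unrestricted regression fit.
- High-dimensional pivotal tests such as [6], and adaptive minimax tests such as [7], concern parametric nulls. Comminges and Dalalyan [8] solve the minimax problem for a *specified* direction.

**What is new.** To my knowledge, none of the following was known.

1. A pivotal limit holds *uniformly* over the null, without identifiability or a density, in growing dimension (Theorem 1). Every null law allowed in [1] is covered.
2. The same test has omnibus root-$n$ power, with no differentiability of the design density (Theorem 2).
3. The smoothness threshold 1/2 for achieving 1 and 2 together is sharp (Theorem 3).
4. The minimax rate against $s$-smooth $k$-index alternatives, $2\le k<p$, is $(\sqrt{p\log n}/n)^{2s/(4s+k)}$ for $s\ge k/4$ and $p$ up to a small power of $n$. It is attained adaptively, for every bounded design (Theorem 4).

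**Borrowed ideas.** The weights adapt balancing and debiasing constructions [9–11]. The pilot estimator uses a net of directions as in [12]. Screens of vanishing level follow [13], and differencing neighbours follows [14]. The lower bounds use the mixture methods of [15, 16].

**Limitations.** The test searches a net of directions, so it is not computationally efficient for large $p$. Its tuning constants are chosen for the proofs. Smoothness exactly 1/2 is not settled, and for $k=p$ a logarithmic gap remains.

## 2. The test and the theorems

We write $a\cdot b$ and $|a|$ in $\mathcal H$ and in Euclidean spaces, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ in $L^2=L^2(P_X;\mathcal H)$.

We observe $3n$ independent copies of $(X,Y)$, with $n$ even. They form two pilot blocks of size $n$ and a main block $(X_i,Y_i)_{i\le n}$. The empirical inner product and norm on the main block are $\langle\cdot,\cdot\rangle_n$ and $\|\cdot\|_n$.

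Throughout, $n$ is large and $p\le n^{1-c_0}$ for a fixed $c_0>0$. Constants $c,C$ may change from line to line. Put
$$\ell=e^{(\log\log n)^2},\quad \gamma=\tfrac12+(\log n)^{-1/2},\quad h=n^{-1/(2\gamma+1)},\quad \epsilon=\ell^2\{h^\gamma+(p/n)^{1/3}\},\quad J=\lfloor\log n\rfloor .$$
Then $\ell$ dominates every power of $\log n$, and $h^{2\gamma}=(nh)^{-1}\le n^{-1/2}e^{-\sqrt{\log n}/3}$. Hence, for every $C$,
$$\ell^C\epsilon\to0,\qquad \ell^C\sqrt n\,h^{2\gamma}\to0. \tag{1}$$

### The null class

Let $\mathcal M_n$ be the set of functions $g(\beta\cdot x)$ with $|\beta|=1$, $|g|\le\ell$ and $|g(z)-g(z')|\le\ell|z-z'|^\gamma$. Let $\mathcal P_n$ be the set of laws that satisfy
$$E|Y|^4\le\ell^4,\qquad E[\,|Y-m(X)|^2\mid X]\le\ell^2, \tag{M}$$
and for which some $f_*=g(\beta\cdot x)\in\mathcal M_n$ satisfies
$$P\big(|X|\le n,\ |\beta\cdot X|\le\ell,\ m(X)=f_*(X)\big)\ge1-n^{-2}.$$

Consider a fixed null law with $Ee^{c|X|}<\infty$, $E|Y|^4<\infty$ and bounded conditional variance. Suppose its link is Hölder of a fixed order above 1/2 on each $[-R,R]$, with a constant polynomial in $R$. Freezing the link outside $[-\log^2n,\log^2n]$ shows that this law lies in $\mathcal P_n$ for large $n$. This covers the null laws of [1].

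### The statistic

**Pilot.** Let $\mathcal N$ be an $n^{-2}$-net of the unit sphere with $|\mathcal N|\le n^{3p}$. For $b\in\mathcal N$, define $\hat f_b$ on each cell $\{jh\le b\cdot x<(j+1)h\}$ as the average of the first-block responses in that cell, projected on the ball of radius $\ell$. Set it to $0$ on empty cells.

Put $\tau=\ell(n/p)^{1/6}$ and $\bar Y=Y\mathbf 1\{|Y|\le\tau\}$. Let $\hat f$ be the $\hat f_b$ that minimises $\sum|\bar Y-\hat f_b(X)|^2$ over the second block.

**Weights.** Fix functions $u_1,u_2,\dots:\mathbb R^p\to\mathcal H$ with $|u_j|\le1$ whose span is dense in $L^2$ for every $P_X$. For example, take $e\cos(t\cdot x)$ and $e\sin(t\cdot x)$, with $t\in\mathbb Q^p$ and $e$ in an orthonormal basis. Define
$$\mathcal C=\{f\in\mathcal M_n:\|f-\hat f\|_n<\ell\epsilon\},$$
$$\mathcal W=\Big\{w\in\mathcal H^n:\ \max_i|w_i|\le\ell,\ \ |\langle w,f-\hat f\rangle_n|\le\ell^{-2}n^{-1/2}\ \text{ for all }f\in\mathcal C\Big\}.$$
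The set $\mathcal W$ is closed and convex and contains $0$. Let $w_j=(w_{ji})_{i\le n}$ be the $\|\cdot\|_n$-projection of $u_j$ on $\mathcal W$. A countable dense subclass of $\mathcal M_n$ gives the same $\mathcal W$, so $w_j$ is measurable.

**Scores.** Let $\hat\eta_i=\big(w_{ji}\cdot(Y_i-\hat f(X_i))\big)_{j\le J}$, and let $\xi\sim N(0,I_J)$ be independent of the data. Put
$$S=n^{-1/2}\sum_i\hat\eta_i+\xi/\ell,\qquad \hat\Sigma=n^{-1}\sum_i\hat\eta_i\hat\eta_i^\top+\ell^{-2}I_J .$$
The vanishing randomisation $\xi/\ell$ keeps the limit exact when the scores are degenerate.

For a positive definite $\Sigma$ with lower triangular Cholesky factor $\Gamma$, let
$$Q(y,\Sigma)=\sum_{j\le J}\lambda_j(\Gamma^{-1}y)_j^2,\qquad\lambda_j=(\pi j)^{-2}.$$
With $u_0=\hat f/\ell$, the test statistic is
$$T=\begin{cases}\infty&\text{if }\max_{0\le j\le J}|\langle u_j,Y-\hat f\rangle_n|>\epsilon,\\ Q(S,\hat\Sigma)&\text{otherwise.}\end{cases}$$

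Let $N_j$ be independent standard normal variables. Then $\omega^2=\sum_{j\ge1}\lambda_jN_j^2$ has the Cramér–von Mises law. For $\alpha\in(0,1)$ we reject when $T$ exceeds its upper $\alpha$-quantile $c_\alpha$.

### Results

**Theorem 1 (uniform null law).**
$$\sup_{P\in\mathcal P_n}\ \sup_{t\in\mathbb R}\ |P(T\le t)-P(\omega^2\le t)|\to0 .$$

Put $d_\beta(m)=\|m-E[m(X)\mid\beta\cdot X]\|$ and $d(m)=\inf_{|\beta|=1}d_\beta(m)$. Thus $d(m)$ is the distance from $m$ to all measurable single-index functions.

Call a pair $(P_X,f_0)$, with $f_0=g_0(\beta_0\cdot x)$ and $|\beta_0|=1$, *regular* if the following hold.

- **(R1)** $Ee^{c|X|}<\infty$, $g_0$ is $C^1$, and $g_0'$ grows at most polynomially.
- **(R2)** In some linear coordinates $(z,v)$ with $z=\beta_0\cdot x$, we have $P_X=q(z,v)\,dz\,\nu(dv)$ for a locally finite measure $\nu$. The function $q$ is bounded away from zero on compact subsets of an open set $\Omega$ with $P_X(\Omega)=1$.
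- **(R3)** $d_\beta(f_0)\ge c\min_\pm|\beta\pm\beta_0|$ for all unit $\beta$.

Condition (R2) allows discrete covariates. Condition (R3) says that the profile least-squares risk has a unique nondegenerate minimum. Given (R1), both hold if $X$ has a lower semicontinuous Lebesgue density and $P(g_0'(\beta_0\cdot X)\ne0)>0$; see Section 4.

The tangent space of the null at $f_0$ is
$$\mathcal T=\mathcal T_0+\{g_0'(\beta_0\cdot x)\,\theta\cdot x:\theta\in\mathbb R^p\},$$
where $\mathcal T_0$ consists of the $L^2$ functions of $\beta_0\cdot x$. It is closed in $L^2$.

**Theorem 2 (power).** Let $p$ be fixed.

(a) Under any fixed law with $E|Y|^2<\infty$ and $d(m)>0$, we have $P(T>c_\alpha)\to1$.

(b) Let $(P_X,f_0)$ be regular, $\delta\in L^2\setminus\mathcal T$, and $0<r_n\to0$. Suppose that $X\sim P_X$ and $m=f_0+r_n\delta$, and that $E|Y|^4$ and $E[|Y-m(X)|^2\mid X]$ are bounded uniformly in $n$. Then:

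- $\liminf P(T>c_\alpha)>\alpha$ if $\liminf\sqrt n\,r_n>0$;
- $P(T>c_\alpha)\to1$ if $\sqrt n\,r_n\to\infty$.

Let $\mathcal Q(\gamma_0)$ be the following class of null laws. The response is $Y\in\{-1,1\}$, and $X=(Z,V)$ has a continuous density on $[0,1]^2$ with values in $[1/2,3/2]$. The regression function is $g(z)$, with $|g(z)-g(z')|\le|z-z'|^{\gamma_0}$. For $\gamma_0>1/2$ we have $\mathcal Q(\gamma_0)\subset\mathcal P_n$ for large $n$.

**Theorem 3 (the threshold is sharp).** Let $0<\gamma_0<1/2$. There is a sequence $r_n=n^{-2\gamma_0/(2\gamma_0+1)+o(1)}\gg n^{-1/2}$ with the following property. For any tests $\phi_n$ with $\limsup_n\sup_{\mathcal Q(\gamma_0)}E\phi_n\le\alpha$, there are a regular pair $(P_X,f_0)$ and a bounded nonzero $\delta\perp\mathcal T$ such that
$$\liminf E\phi_n\le\alpha$$
under the binary laws with $m=f_0+r_n\delta$.

Finally, let $\mathcal A(k,s,L,\rho)$ be the set of all laws with $|X|\le1$, $|Y|\le1$, $d(m)\ge\rho$ and $m(x)=G(B^\top x)$. Here $B$ is any $p\times k$ matrix with orthonormal columns. The derivatives of $G:\mathbb R^k\to\mathcal H$ up to order $r=\lceil s\rceil-1$ are bounded by $L$, and those of order $r$ are $(s-r)$-Hölder with constant $L$.

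For $|Y|\le1$, Section 6 adds a second screen to $T$. This gives a statistic $T^+\ge T$ that does not depend on $(k,s,L)$.

**Theorem 4 (minimax rate).** For laws with $|Y|\le1$, Theorems 1 and 2 hold for $T^+$. Fix $k\ge2$, $s\ge k/4$ and $L>0$. Let $k\le p\le n^{1/(16s+4k)}$ and
$$\rho_n=\big(\sqrt{p\log n}\,/\,n\big)^{2s/(4s+k)} .$$
There are $c,C>0$, depending only on $(k,s,L)$, such that:

(a) $\inf_{\mathcal A(k,s,L,C\rho_n)}P(T^+>c_\alpha)\to1$.

(b) If $p>k$, any tests $\phi_n$ of uniform asymptotic level $\alpha$ over $\mathcal P_n\cap\{|Y|\le1\}$ satisfy $\limsup\inf_{\mathcal A(k,s,L,c\rho_n)}E\phi_n\le\alpha$.

Both lower bounds use binary responses, for which the mean and law hypotheses coincide.

## 3. The null law

**Lemma 1.** Assume (M). Let $f_*=g(\beta\cdot x)\in\mathcal M_n$, and suppose that $G=\{|x|\le n,\ |\beta\cdot x|\le\ell\}$ has probability at least $1-n^{-2}$. Then
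$$E\|\hat f-f_*\|_n^2=E\|\hat f-f_*\|^2\le C\big(\|m-f_*\|^2+\epsilon^2/\ell\big).$$

*Proof.* The equality holds because $\hat f$ is independent of the main block.

*One good candidate.* Take $b\in\mathcal N$ within $n^{-2}$ of $\beta$. Let $\tilde f=g(jh)$ on the $j$-th cell $A_j$ of $b$. On $G\cap A_j$ we have $|\beta\cdot x-jh|\le2h$, so $\|\tilde f-f_*\|^2\le C\ell^2h^{2\gamma}$.

Given that $A_j$ contains $n_j\ge0$ pilot points, the mean squared distance between the value of $\hat f_b$ on $A_j$ and $g(jh)$ is at most
$$2\ell^2/(n_j+1)+E[\,|m-\tilde f|^2\mid X\in A_j].$$
Also $E(n_j+1)^{-1}\le1/(nP_X(A_j))$. At most $C\ell/h$ cells meet $G$, and the remaining cells contribute at most $4\ell^2n^{-2}$. Summing over cells gives
$$E\|\hat f_b-f_*\|^2\le C(\|m-f_*\|^2+\ell^3h^{2\gamma}).$$

*Truncation.* Let $\bar m=E[\bar Y\mid X]$. Writing $Y=(Y-m)+(m-f_*)+f_*$ gives
$$|m-\bar m|\le|m-f_*|+2\ell\,P(|Y|>\tau\mid X)^{1/2}.$$
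By (M), $\|m-\bar m\|\le\|m-f_*\|+2\ell(p/n)^{1/3}$.

*Selection.* For $|f|\le\ell$, the variable $\Lambda_f=|\bar Y-f|^2-|\bar Y-\bar m|^2$ satisfies
$$E\Lambda_f=\|f-\bar m\|^2,\qquad|\Lambda_f|\le4\tau^2,\qquad E\Lambda_f^2\le16\tau^2E\Lambda_f .$$
Condition on the first block and apply Bernstein's inequality. With probability at least $1-2e^{-x}$, for every candidate $f$ the second-block mean of $\Lambda_f$ is within $\frac12E\Lambda_f+C\tau^2(\log|\mathcal N|+x)/n$ of $E\Lambda_f$. Integrating in $x$,
$$E\|\hat f-\bar m\|^2\le3E\|\hat f_b-\bar m\|^2+C\ell^3(p/n)^{2/3}.$$
The three bounds together prove the lemma. ∎

Whenever $E|Y|^2\le\ell^2$, Chebyshev's inequality conditional on the pilot blocks gives
$$\max_{0\le j\le J}\big|\langle u_j,Y-\hat f\rangle_n-\langle u_j,m-\hat f\rangle\big|=O_P(\ell\sqrt{J/n})=o_P(\epsilon). \tag{2}$$

Let $\mathcal F$ be generated by the pilot blocks and $X_1,\dots,X_n$. The weights are $\mathcal F$-measurable. Define
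$$\eta_i=\big(w_{ji}\cdot(Y_i-m(X_i))\big)_{j\le J},\qquad \Sigma=n^{-1}\sum_iE[\eta_i\eta_i^\top\mid\mathcal F]+\ell^{-2}I_J,$$
with Cholesky factor $\Gamma$. Put $\mu_j=\sqrt n\langle w_j,m-\hat f\rangle_n$ and $\vartheta=\Gamma^{-1}\mu$.

**Lemma 2.** Assume (M) and $E\|m-\hat f\|^2\le\ell^2\epsilon^2$. Then $Q(S,\hat\Sigma)=(1+o_P(1))Q(S,\Sigma)$, and
$$\sup_t\Big|P(Q(S,\Sigma)\le t\mid\mathcal F)-P\Big(\sum_{j\le J}\lambda_j(N_j+\vartheta_j)^2\le t\,\Big|\,\mathcal F\Big)\Big|=o_P(1).$$

*Proof.* Replacing $\hat\eta_i$ by $\eta_i$ changes each entry of $\hat\Sigma$ by at most $\ell^C\epsilon$ in $L^1$, by Cauchy–Schwarz. The resulting entry is within $4\ell^4/\sqrt n$ in $L^2$ of the corresponding entry of $\Sigma$. By (1), $\|\hat\Sigma-\Sigma\|_{\rm op}=o_P(\ell^{-2})$. Since $\Sigma\succeq\ell^{-2}I$, the matrix $\hat\Sigma$ lies between $(1-o_P(1))\Sigma$ and $(1+o_P(1))\Sigma$.

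Let $[j]$ denote the first $j$ coordinates. As $\Gamma$ is triangular,
$$\sum_{i\le j}(\Gamma^{-1}y)_i^2=y_{[j]}^\top\Sigma_{[j]}^{-1}y_{[j]}. \tag{3}$$
Since $\lambda_j$ decreases, $Q$ is a fixed nonnegative combination of these forms. This proves the first claim.

For the second we use Bentkus's theorem [17]. If independent centred vectors $\zeta_i\in\mathbb R^J$ have total covariance $I$, then the law of $\sum\zeta_i$ differs from $N(0,I)$ on convex sets by at most $CJ^{1/4}\sum E|\zeta_i|^3$.

Write $\xi=n^{-1/2}\sum\xi_i$ with independent $\xi_i\sim N(0,I)$. Apply the theorem, given $\mathcal F$, to $\zeta_i=n^{-1/2}\Gamma^{-1}(\eta_i+\xi_i/\ell)$. We have $\Gamma^{-1}S=\vartheta+\sum\zeta_i$, and the sets concerned are ellipsoids. The error bound has expectation at most $\ell^C/\sqrt n$. ∎

**Proof of Theorem 1.** It suffices to argue along an arbitrary sequence of laws in $\mathcal P_n$. Cauchy–Schwarz gives $\|m-f_*\|^2\le4\ell^2/n$. By Lemma 1, both $E\|m-\hat f\|^2$ and $E\|f_*-\hat f\|_n^2$ are $O(\epsilon^2/\ell)$.

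Hence, with probability tending to one, three things hold: $T=Q(S,\hat\Sigma)$, by (2); $f_*\in\mathcal C$; and $m(X_i)=f_*(X_i)$ for all $i$.

On this event $|\mu_j|\le\ell^{-2}$, by the definition of $\mathcal W$. So $|\vartheta|\le\sqrt J/\ell\to0$. Lemma 2 shows that $T$ converges in law to $\omega^2$, whose distribution function is continuous. ∎

## 4. Power

**Proof of Theorem 2(a).** Choose a finite combination $\bar u$ of the $u_j$, $j\ge1$, with $\|m-\bar u\|\le d(m)/2$. Since $\hat f$ is single-index, $\|m-\hat f\|\ge d(m)$. Therefore
$$\langle\bar u-\ell u_0,m-\hat f\rangle=\|m-\hat f\|^2-\langle m-\bar u,m-\hat f\rangle\ge d(m)^2/2 .$$
So $\max_{0\le j\le J}|\langle u_j,m-\hat f\rangle|\ge c/\ell\gg\epsilon$, and (2) gives $P(T=\infty)\to1$. ∎

**The sufficient condition for regularity.** If $X$ has a lower semicontinuous density $q$, then (R2) holds with $\Omega=\{q>0\}$. For (R3), choose a unit $e\in\mathcal H$ and a ball $B(x_0,2r)$ on which $q\ge c$ and $e\cdot g_0'(\beta_0\cdot x)\ge c$.

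Given $\beta$, there is a unit $a\perp\beta$ with $a\cdot\beta_0\ge2^{-1/2}\min_\pm|\beta\pm\beta_0|$. For any $g$, the function $F=f_0-g(\beta\cdot x)$ satisfies
$$e\cdot\{F(x+ra)-F(x)\}\ge cr\,a\cdot\beta_0\qquad\text{on }B(x_0,r).$$
Squaring and integrating gives (R3).

The next lemma replaces smoothness assumptions on the design. The functions it constructs depend on the unknown $q$, but they are used only in the proof.

**Lemma 3.** At a regular pair, $\mathcal T^\perp$ has a dense subspace $\mathcal D$ of bounded functions with the following property. For each $\psi\in\mathcal D$ there are a finite-rank orthogonal projection $\Pi$ of $\mathcal H$ with $\Pi\psi=\psi$, and a constant $C$, such that
$$|\langle\psi,f-f_0\rangle|\le C\|\Pi(f-f_0)\|^2\quad\text{for every single-index }f\in L^2 .$$

*Proof.* **Density.** Call a function *elementary* if it has the form $a(z)b(v)e/q(z,v)$, where:

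- $e\in\mathcal H$;
- $I\times V\subset\Omega$ for a compact interval $I$ and a compact set $V$ with $\nu(V)>0$;
- $a$ is smooth with compact support in the interior of $I$;
- $b$ is bounded, vanishes off $V$, and satisfies $\int b\,d\nu=0$.

Elementary functions are bounded. Their span $\mathcal D_0$ is orthogonal to $\mathcal T_0$.

Conversely, let $F\perp\mathcal D_0$. The products $abe$ span a dense subspace of $L^2(I)\otimes L_0^2(V,\nu)\otimes\mathcal H$, where $L^2_0$ denotes the mean-zero functions. Hence $F$ is almost everywhere a function of $z$ on each such $I\times V$.

Apply this to the countably many cases in which $I$ has rational endpoints and $V$ is a finite union of closed rational boxes. For almost every $z$, the function $F(z,\cdot)$ is then $\nu$-a.e. constant on every such $V$ inside the section $\Omega_z$, and therefore on all of $\Omega_z$. So $F\in\mathcal T_0$, and $\mathcal D_0$ is dense in $\mathcal T_0^\perp$.

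The space $\mathcal T^\perp$ is closed and has finite codimension in $\mathcal T_0^\perp$. Hence $\mathcal D=\mathcal D_0\cap\mathcal T^\perp$ is dense in $\mathcal T^\perp$.

**Choice of $\Pi$.** Write $\psi\in\mathcal D$ as a finite sum of elementary functions. Let $f$ have direction $\beta$, with the sign chosen so that $\beta\cdot\beta_0\ge0$. Comparing $f_0$ with $g_0(\beta\cdot x)$ gives
$$d_\beta(f_0-\Pi f_0)\le|\beta-\beta_0|\,\Big\||X|\sup_{|z|\le|X|}|g_0'(z)-\Pi g_0'(z)|\Big\| .$$
By (R1) and dominated convergence, the last norm tends to zero as $\Pi$ increases to the identity.

By (R3) we can therefore fix $\Pi$, with range containing the vectors $e$ of all summands of $\psi$, so that $d_\beta(\Pi f_0)\ge c|\beta-\beta_0|$ for all such $\beta$. With $\Delta=\|\Pi(f-f_0)\|$, this gives $|\beta-\beta_0|\le C\Delta$.

**The bound.** If $\Delta$ exceeds a fixed small constant, Cauchy–Schwarz suffices. Otherwise we can write $\Pi f=g(z+t\cdot v)$ with $|t|\le C\Delta$. Put $\kappa=g-\Pi g_0$. By (R1),
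$$\|\kappa(z+t\cdot v)\|\le\Delta+C|t|\le C\Delta .$$

Consider one summand $\psi_1=abe/q$. Fix a compact interval $I'$ in the interior of $I$ whose interior contains the support of $a$. As $t$ is small and $q$ is bounded below on $I\times V$, we have $\int_{I'}|\kappa|^2dz\le C\Delta^2$. A change of variable and $\int b\,d\nu=0$ give
$$\langle\psi_1,f-f_0\rangle=\iint\{a(z-t\cdot v)-a(z)\}\,b(v)\;e\cdot\{g_0(z)+\kappa(z)\}\,dz\,d\nu .$$
The integrand vanishes for $z\notin I'$, so the part containing $\kappa$ is $O(|t|\Delta)$.

Expanding $a$ to first order and integrating by parts, the part containing $g_0$ equals $\langle\psi_1,g_0'(z)\,t\cdot v\rangle+O(|t|^2)$. The linear terms sum to zero over the summands, because $\psi\perp\mathcal T$. ∎

From now on assume the setting of Theorem 2(b), and put $R=\log^2n$. With probability tending to one, $|X_i|\le R$ for all $i$.

Let $\kappa$ be bounded and Lipschitz, $\theta\in\mathbb R^p$ and $t\in\{0,n^{-1/2}\}$. For large $n$, the function
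$$f_t(x)=(g_0+t\kappa)\big((\beta_0+t\theta)\cdot x\big)$$
agrees on $\{|x|\le R\}$ with a member of $\mathcal M_n$, obtained by freezing the link. Let $f_*$ be this member for $t=0$. By (R1), $\|f_*-f_0\|=o(1/n)$. Lemma 1 gives
$$E\|\hat f-f_0\|_n^2=E\|\hat f-f_0\|^2\le C(r_n^2+\epsilon^2/\ell). \tag{4}$$

Write $u=u^\parallel+u^\perp$ for the decomposition along $\mathcal T\oplus\mathcal T^\perp$.

**Lemma 4.** If $r_n\le\sqrt\ell\,\epsilon$, then $\|w_j-u_j^\perp\|_n\to0$ in probability for each fixed $j\ge1$.

*Proof.* Write $w=w_j$ and $u=u_j$. Since $0\in\mathcal W$, we have $\|w\|_n\le1$. By (4), $\|\hat f-f_0\|_n=o_P(\ell\epsilon)$.

**Step 1: $w$ is asymptotically orthogonal to $\mathcal T$.** Take $t=n^{-1/2}$. By dominated convergence,
$$(f_t-f_0)/t\to\dot f:=\kappa(\beta_0\cdot x)+g_0'(\beta_0\cdot x)\,\theta\cdot x\quad\text{in }L^2 .$$
With probability tending to one, both $f_t$ and $f_0$ agree on the sample with members of $\mathcal C$. In that case $|\langle w,(f_t-f_0)/t\rangle_n|\le2\ell^{-2}$. Hence $\langle w,\dot f\rangle_n=o_P(1)$. The functions $\dot f$ are dense in $\mathcal T$, so $\langle w,u^\parallel\rangle_n=o_P(1)$.

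**Step 2: each $\psi\in\mathcal D$ lies in $\mathcal W$ with probability tending to one.** Take $\Pi$ from Lemma 3. For $f\in\mathcal M_n$ put $F=\Pi(f-f_*)\mathbf 1\{|x|\le R\}$. These functions are bounded by $2\ell$.

For $y\le1$, their log covering number at radius $y$ in the supremum norm is at most $\ell^Cy^{-1/\gamma}$. This follows by combining a net of directions with the classical bound $CR(\ell/y)^{1/\gamma}$ for each of the finitely many coordinates of the link.

Apply Bernstein's inequality to $|F|^2$ on an $h^\gamma$-net, whose log-cardinality is at most $\ell^Cnh^{2\gamma}$. With probability tending to one,
$$\|F\|\le2\|F\|_n+\ell^Ch^\gamma\quad\text{for all }f\in\mathcal M_n .$$
Since $p$ is fixed, $\epsilon\le2\ell^2h^\gamma$. So, with probability tending to one, every $f\in\mathcal C$ has $\|F\|\le\ell^Ch^\gamma$.

We now use [18, Lemma 3.4.2]. Consider a class of real functions bounded by $M$, with $L^2$ norms below $\sigma$ and bracketing integral $\mathcal J=\int_0^\sigma\sqrt{1+\log N_{[\,]}(y)}\,dy$. The expected supremum of the difference between sample and population means is at most
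$$C\{\mathcal J/\sqrt n+M\mathcal J^2/(n\sigma^2)\}.$$
Apply this to the functions $\psi\cdot F$ with $\|F\|\le\ell^Ch^\gamma$, taking $\sigma$ of the form $\ell^Ch^\gamma$. Since $(1-1/(2\gamma))^{-1}\le\sqrt{\log n}$,
$$\mathcal J\le\ell^Ch^{\gamma-1/2}=\ell^C\sqrt n\,h^{2\gamma}.$$
Hence $\sup|\langle\psi,F\rangle_n-\langle\psi,F\rangle|=O_P(\ell^Ch^{2\gamma})$ over this class.

By Lemma 3, also $|\langle\psi,F\rangle|\le\ell^Ch^{2\gamma}$ on the class, since the restriction to $|x|\le R$ costs only $o(1/n)$.

Given the pilot blocks, $\langle\psi,\hat f-f_0\rangle_n$ has mean $O(\|\hat f-f_0\|^2)$, again by Lemma 3. Its standard deviation is $O(\|\hat f-f_0\|/\sqrt n)$. Combining these bounds with (4) and (1),
$$\sup_{f\in\mathcal C}|\langle\psi,f-\hat f\rangle_n|=O_P(\ell^Ch^{2\gamma})=o_P(\ell^{-2}n^{-1/2}).$$
As $\psi$ is bounded, Step 2 follows.

**Step 3: conclusion.** By Step 2, $\|w-u\|_n\le\|\psi-u\|+o_P(1)$ for each $\psi\in\mathcal D$. Letting $\psi$ approach $u^\perp$ gives $\|w-u\|_n\le\|u^\parallel\|+o_P(1)$. With Step 1,
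$$\|w-u^\perp\|_n^2=\|w-u\|_n^2+2\langle w-u,u^\parallel\rangle_n+\|u^\parallel\|_n^2\le(1-2+1)\|u^\parallel\|^2+o_P(1).\qquad∎$$

**Proof of Theorem 2(b).** By passing to subsequences, it suffices to treat two cases.

*Case $r_n\le\sqrt\ell\,\epsilon$.* Since $\delta^\perp\ne0$, some $j$ has $\langle u_j^\perp,\delta\rangle=\langle u_j,\delta^\perp\rangle\ne0$. We have $P(f_*\in\mathcal C)\to1$, so Lemma 4 gives
$$\mu_j=o_P(1)+\sqrt n\,r_n\{\langle u_j^\perp,\delta\rangle+o_P(1)\}.$$
Also $\Sigma_{jj}\le C$, because $\|w_j\|_n\le1$ and the conditional variance is bounded. By (3), $\sum_{i\le j}\vartheta_i^2\ge\mu_j^2/\Sigma_{jj}$. Hence $\max_{i\le j}|\vartheta_i|\ge c\sqrt n\,r_n$ with probability tending to one.

The variable $(N_1+y)^2$ is strictly stochastically increasing in $|y|$. Lemma 2 applies by (4), and $T\ge Q(S,\hat\Sigma)$. So for any $0<y<\liminf\sqrt n\,r_n$,
$$\liminf P(T>c_\alpha)\ge\min_{i\le j}P\Big(\lambda_i(N_i+cy)^2+\sum_{i'\ne i}\lambda_{i'}N_{i'}^2>c_\alpha\Big).$$
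The right side exceeds $\alpha$, and it tends to 1 as $y\to\infty$.

*Case $r_n>\sqrt\ell\,\epsilon$.* Choose $\psi\in\mathcal D$ with $\langle\psi,\delta\rangle=1$. By (4) and Lemma 3,
$$\|m-\hat f\|=O_P(r_n),\qquad\langle\psi,m-\hat f\rangle=r_n+O_P(r_n^2).$$
Given $M$, choose a finite combination $\bar u$ of the $u_j$ with $\|\bar u-\psi\|\le1/(2M)$. On the event $\|m-\hat f\|\le Mr_n$,
$$\langle\bar u,m-\hat f\rangle\ge r_n(1/2-o_P(1)).$$
Since $r_n\gg\epsilon$ and $M$ is arbitrary, (2) gives $P(T=\infty)\to1$. ∎

## 5. Proof of Theorem 3

**Construction.** Let $\chi(t)=\cos(\pi t/2)\mathbf 1\{|t|\le1\}$, so that $\sum_{l\in\mathbb Z}\chi(t-l)^2=1$. With independent uniform signs $s_{jl}$, put
$$\zeta_j(z)=\sum_ls_{jl}\,\chi(2^jz-l),\qquad b_j=\frac1{8j^2},\qquad q(z,v)=1+\cos(2\pi v)\sum_{j\ge1}b_j\zeta_j(z).$$
Then $E\zeta_j(z)=0$, $E\zeta_j(z)^2=1$ and $|\zeta_j|\le2$. Also $|\zeta_j(z)-\zeta_j(z')|\le4(2^j|z-z'|)^{\gamma_0}$.

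For every choice of signs, $q$ is a continuous density on $[0,1]^2$ with values in $[1/2,3/2]$, and its $Z$-marginal is uniform. Together with $f_0=z/4$ it forms a regular pair, with $\mathcal T=\{\kappa(z)+cv\}$.

The function $\delta=\cos(2\pi v)/q$ is bounded and orthogonal to $\mathcal T$, because $\cos(2\pi v)$ is orthogonal to $1$ and $v$ on $[0,1]$.

Choose $K$ with $2^K\asymp n^{2/(2\gamma_0+1)}\log n$. Put $a=2^{-K\gamma_0}/8$ and $r_n=ab_K$, which has the stated order. With design $q$, compare
$$m_0=z/4+a\zeta_K(z)\qquad\text{and}\qquad m_1=z/4+r_n\delta .$$
Both are bounded by 1/2, and $m_0$ defines a law in $\mathcal Q(\gamma_0)$. Let $\bar P_0$ and $\bar P_1$ be the laws of the sample, averaged over the signs.

**The mixtures are close.** Call an observation *isolated* if no other $Z$-value lies within $2^{1-K}$ of its own. The level-$K$ signs that enter $\zeta_K(Z_i)$ for an isolated $i$ affect no other observation.

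Condition on all the $Z_i$ and on all signs except these. The conditioning variables have the same law under both hypotheses, and the pairs $(V_i,Y_i)$ are conditionally independent.

For fixed signs, the two conditional densities of $(V,Y)$ given $Z=z$ differ by
$$\tfrac y2\{a\,q\,\zeta_K(z)-r_n\cos(2\pi v)\}.$$
Averaging over the level-$K$ signs turns $q\zeta_K$ into $b_K\cos(2\pi v)$, so the difference becomes zero. Isolated observations therefore have the same conditional law under both hypotheses.

Every other observation contributes Kullback–Leibler divergence at most $Ca^2$. The expected number of these observations is at most $Cn^22^{-K}$. Therefore
$$\mathrm{KL}(\bar P_0,\bar P_1)\le Cn^22^{-K(1+2\gamma_0)}\to0 .$$

It follows that $\limsup\bar E_1\phi_n\le\alpha$. By Fatou's lemma, the average over the signs of $\liminf_nE_{m_1}\phi_n$ is at most $\alpha$. So one fixed choice of signs, and hence one fixed pair $(q,\delta)$, has $\liminf_nE_{m_1}\phi_n\le\alpha$. ∎

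## 6. Proof of Theorem 4

### The second screen

Fix $b\in\mathcal N$. Sort the main block by $b\cdot X_i$, breaking ties by index, and form $n/2$ pairs of consecutive observations. For a pair $l=(i,i')$ put
$$(\partial Y)_l=(Y_i-Y_{i'})/2,\qquad(\partial f)_l=(f(X_i)-f(X_{i'}))/2 .$$
Write $\mu=\partial m$ and $|\mu|^2=\sum_l|\mu_l|^2$. For a real matrix $A$ and $y\in\mathcal H^{n/2}$, write $A[y]=\sum A_{ll'}\,y_l\cdot y_{l'}$.

Take $2\le k\le p$, a $p\times k$ matrix $B$ with columns in $\mathcal N$, and integers $0\le r,K\le\log_2n$. Let $V_j$ be the space of real functions $v(B^\top x)$, where $v$ is a polynomial of degree at most $r$ on each of the $2^{jk}$ dyadic cubes of $[-1,1]^k$ and is zero outside. Its dimension is at most $D_j=(r+1)^k2^{jk}$.

Let $I_K$ be the set of all pairs. For $j=K,\dots,0$, let $\Pi_j$ be the orthogonal projection of $\mathbb R^{n/2}$ on $\{\mathbf 1_{I_j}\partial f:f\in V_j\}$, and put
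$$I_{j-1}=\{l:(\Pi_j)_{ll}>1/2\}\subset I_j .$$
Pairs of high leverage are thus passed to the next coarser space. This step is what allows an arbitrary design. Define
$$A=\sum_{j=0}^K(\Pi_j-\operatorname{diag}\Pi_j).$$
Then $|I_{j-1}|\le2D_j$, $\|A\|_F\le\sum_{j\le K}\sqrt{D_j}$ and $\|A\|_{\rm op}\le K+1\le\ell$.

Put $x_k=5kp\log n$. Say that $b$ is *rejected* if, for some $(k,B,r,K)$,
$$A[\partial Y]>128\|A\|_F\sqrt{x_k}+\ell^5x_k .$$
Set $T^+=\infty$ if every $b\in\mathcal N$ is rejected, and $T^+=T$ otherwise.

### Concentration

For independent vectors $\zeta,\zeta'$ of independent uniform signs, and a real matrix $H$,
$$E\exp(\zeta^\top H\zeta')\le\det(I-H^\top H)^{-1/2}\le\exp\|H\|_F^2\qquad\text{if }\|H\|_{\rm op}^2\le\tfrac12 . \tag{5}$$
The first inequality replaces the signs by standard Gaussians, using $\cosh y\le e^{y^2/2}$ twice.

**Lemma 5.** Let $|Y|\le1$. Given the covariates, with probability at least $1-4e^{-x}$,
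$$|A[\partial Y]-A[\mu]|\le128\big\{\|A\|_F\sqrt x+\|A\|_{\rm op}(x+|\mu|\sqrt x)\big\}.$$

*Proof.* This is the standard decoupling proof of the Hanson–Wright inequality. The vectors $e_l=(\partial Y)_l-\mu_l$ are independent, centred and bounded by 2.

By Hoeffding's inequality, the linear term $2\sum(A\mu)_l\cdot e_l$ exceeds $\sqrt{8x}\,|A\mu|$ in absolute value with probability at most $2e^{-x}$.

Since $A$ has zero diagonal, $A[e]=4E_I\sum_{l\in I,\,l'\notin I}A_{ll'}\,e_l\cdot e_{l'}$, where $I$ is a uniformly random subset. Apply Jensen's inequality and symmetrise each of the two groups. This gives
$$Ee^{tA[e]}\le E\exp(16t\,\zeta^\top H\zeta'),\qquad H=(A_{ll'}\,e_l\cdot e_{l'})_{l\in I,\,l'\notin I}.$$
The Frobenius and operator norms of $H$ are at most four times those of $A$. For the operator norm, note that $y^\top Hy'=\sum A_{ll'}(y_le_l)\cdot(y'_{l'}e_{l'})$.

By (5), $Ee^{tA[e]/64}\le e^{t^2\|A\|_F^2}$ whenever $2t^2\|A\|_{\rm op}^2\le1$. Chernoff's bound gives $|A[e]|\le128(\|A\|_F\sqrt x+\|A\|_{\rm op}x)$ with probability at least $1-2e^{-x}$. ∎

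### Level

Take a law in $\mathcal P_n$ with $|Y|\le1$, and choose $b\in\mathcal N$ within $n^{-2}$ of its direction $\beta$. With probability at least $1-1/n$, the event in the definition of $\mathcal P_n$ holds for the whole main block.

The link satisfies $|g(z)-g(z')|^2\le4\ell^2|z-z'|$. The gaps in $b\cdot X$ within pairs sum to at most $2\ell+2/n$. Hence
$$|\mu|^2\le\ell^2\sum_{(i,i')}|\beta\cdot(X_i-X_{i'})|\le\ell^2(2\ell+2)\le3\ell^3 ,$$
and so $A[\mu]\le3\ell^4$.

There are at most $n^{4kp}$ matrices $A$ for each $k$. By Lemma 5, $b$ is rejected with probability at most $1/n+\sum_k4n^{-kp}\to0$. Thus $P(T^+\ne T)\to0$ uniformly, and Theorem 1 holds for $T^+$. Theorem 2 holds for $T^+$ because $T^+\ge T$.

### Proof of (a)

Put $M=\lceil(n/\sqrt{p\log n})^{2/(4s+k)}\rceil$. For large $n$,
$$M\ge n^{1/(4s+k)}\ge p^4,\qquad\rho_n\asymp M^{-s},\qquad n\rho_n^2\asymp M^{k/2}\sqrt{p\log n}\gg\ell^Cp\log n . \tag{6}$$

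*The pairs retain the signal.* Fix $b$. Put $Z_i=b\cdot X_i$ and $\sigma_i^2=E\big[\,|m(X_i)-E[m(X_i)\mid Z_i]|^2\mid Z_i\big]$. Then $\sigma_i^2\le1$ and $E\sigma_i^2\ge d(m)^2$.

Given all the $Z_i$, the variables $|\mu_l|^2\in[0,1]$ are independent, with means at least $(\sigma_i^2+\sigma_{i'}^2)/4$. Using $e^{-y}\le1-y/2$ on $[0,1]$ twice,
$$Ee^{-|\mu|^2}\le E\exp\Big(-\sum_i\sigma_i^2/8\Big)\le e^{-nd(m)^2/16}.$$
So $|\mu|^2\ge nd(m)^2/32$ for all $b\in\mathcal N$, except with probability $n^{3p}e^{-nd(m)^2/32}$. This tends to zero by (6).

*The quadratic form detects it.* Take the true $k$, $r=\lceil s\rceil-1$, and $K$ with $2^K\le M<2^{K+1}$. Take $B$ with columns within $n^{-2}$ of the true ones.

By Taylor's theorem, and since $s\ge1/2$, the function $m$ is within $a_j=C(2^{-js}+1/n)$ of $V_j\otimes\mathcal H$, uniformly on the unit ball. Hence
$$(\Pi_j-\operatorname{diag}\Pi_j)[\mu]\ge\sum_{l\in I_j}\{1-(\Pi_j)_{ll}\}|\mu_l|^2-|I_j|a_j^2\ge\tfrac12\sum_{l\in I_j\setminus I_{j-1}}|\mu_l|^2-|I_j|a_j^2 .$$
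Sum over $j$, using $|I_j|\le n$, $|I_j|\le2D_{j+1}$ for $-1\le j<K$, and $k-2s\le k/2$. This gives
$$A[\mu]\ge\tfrac12|\mu|^2-C(nM^{-2s}+M^{k/2}).$$

Also $\|A\|_F\le CM^{k/2}$. Apply Lemma 5 with $x=x_k$ and take a union bound over $b$. With probability tending to one, for every $b$,
$$A[\partial Y]\ge\tfrac14|\mu|^2-C\big(nM^{-2s}+M^{k/2}\sqrt{x_k}+\ell^2x_k\big).$$
By (6), the subtracted term and the rejection threshold are both $O(n\rho_n^2)$. So every $b$ is rejected once $d(m)$ is a large enough multiple of $\rho_n$. All bounds are uniform over the class. ∎

### Proof of (b)

*Construction.* Let $U$ and $W$ be independent and uniform on $[0,1]^k$ and $[0,1]^{p-k}$. Put $X=\big(U/\sqrt{2k},\,W/\sqrt{2(p-k)}\big)$, so that $|X|\le1$. Let $Y=\pm1$, multiplied by a fixed unit vector of $\mathcal H$. The null law has $m=0$.

Let $O$ be the open ball of radius 1/8 at the centre of $[0,1]^k$. Take $\Psi\in C_c^\infty(O)$ such that its last partial derivative $\varphi=\partial\Psi/\partial u_k$ satisfies $\int\varphi^2=1$.

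Put $D=M^k$. For $\zeta\in\mathbb R^D$ define the periodic function
$$G_\zeta(u)=\sum_{j\in\mathbb Z^k}\zeta_{j\bmod M}\,\varphi(Mu-j),\qquad\text{so that}\quad\int_{[0,1]^k}G_\zeta^2=|\zeta|^2/D .$$
Let $\Theta=\{iM^{-1/2}:i=0,\dots,\lfloor M^{1/4}\rfloor\}^{p-k}$. By (6) and $p-k\ge p/(k+1)$, we have $\log|\Theta|\ge cp\log n$.

For a small constant $c_1$, put $a=c_1M^{-s}$. The alternatives are
$$m_{\zeta,\theta}=a\,G_\zeta(U_1,\dots,U_{k-1},U_k+\theta\cdot W),\qquad\zeta\in\{\pm1\}^D,\quad\theta\in\Theta .$$
As linear forms in $X$, the $k$ indices have orthogonal coefficient vectors. Their squared lengths are at most $2k+2p^2M^{-1/2}\le2k+2$. So $m_{\zeta,\theta}$ has the required form and smoothness when $c_1$ is small.

*Separation.* Any single-index function $f$ on $\mathbb R^k$ is invariant under some translation of length 1/4, because $k\ge2$. This translation moves $O$ to a disjoint ball inside the unit cube. Therefore
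$$\int_{[0,1]^k}(\varphi-f)^2\ge\int_O\{(\varphi-f)^2+f^2\}\ge\tfrac12 .$$
Given $W$, the unit cube contains at least $D/2$ complete cells of $m_{\zeta,\theta}$. Applying the bound on each gives $d(m_{\zeta,\theta})^2\ge a^2/4$.

*Correlations.* Define matrices $H_{\theta\theta'}$ by $\langle m_{\zeta,\theta},m_{\zeta',\theta'}\rangle=a^2D^{-1}\zeta^\top H_{\theta\theta'}\zeta'$ for all real $\zeta,\zeta'$. Cauchy–Schwarz gives $\|H_{\theta\theta'}\|_{\rm op}\le1$.

By periodicity, this inner product equals $a^2\int G_\zeta\bar G$. Here $\bar G$ is the average of $G_{\zeta'}$ over the shift $(\theta'-\theta)\cdot W$ of its last argument.

If $\theta\ne\theta'$, some coordinate differs by at least $M^{-1/2}$. Averaging over that coordinate of $W$ gives a difference quotient of the antiderivative $M^{-1}\sum_j\zeta'_{j\bmod M}\Psi(Mu-j)$. This antiderivative has $L^2$ norm $C|\zeta'|/(M\sqrt D)$, and averaging over the other coordinates cannot increase the norm. Hence $\|H_{\theta\theta'}\|_{\rm op}^2\le C/M$ for $\theta\ne\theta'$.

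*Second moment.* Let $\mathcal L$ be the likelihood ratio of the uniform mixture over $(\zeta,\theta)$ against the null. Put $\Lambda=9n^2a^4/D\le9c_1^4p\log n$. Since $\Lambda/D\to0$, inequality (5) applies. Using $\|H\|_F^2\le D\|H\|_{\rm op}^2$,
$$E_0\mathcal L^2=E\big(1+\langle m_{\zeta,\theta},m_{\zeta',\theta'}\rangle\big)^{3n}\le E\exp\big(\Lambda\|H_{\theta\theta'}\|_{\rm op}^2\big)\le|\Theta|^{-1}e^{\Lambda}+e^{C\Lambda/M}.$$
For small $c_1$ the right side tends to 1. The mixture and the null law therefore merge in total variation, which proves (b). ∎

**The case $k=p$.** Drop $W$ and take $M=\lceil n^{2/(4s+p)}\rceil$. The same argument gives $E_0\mathcal L^2\le e^{9c_1^4}$, and hence the lower rate $n^{-2s/(4s+p)}$. Against fully nonparametric alternatives, $T^+$ is therefore optimal up to a factor of at most $(\log n)^{s/(4s+p)}$.
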